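\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}
\newcommand{\g}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

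\title{Spectral Gap for the Fixed-Weight Pattern Chain\\ and Weight Multiplicities in Every Lie Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a fully polynomial randomized approximation scheme for the weight multiplicities of all irreducible finite-dimensional representations of all complex semisimple Lie algebras. The rank is part of the input and the weights are written in binary. We also sample symplectic, orthogonal and ordinary Gelfand--Tsetlin patterns of any prescribed weight in polynomial time. The numbers covered include Kostant's partition function in every type and the number of multigraphs with given degrees.

The algorithm uses an analogue of the two-row heat-bath chain for matrices with fixed margins. In rank $n$ we show that its spectral gap is exactly
\[
\frac{1-\cos(\pi/n)}{n-1}
\]
whenever the Casimir operators of the roots act irreducibly on the weight space, and we reduce every instance to this case. The local inequality behind the gap is an operator form of the Hodge index theorem, and its proof is the same for all four classical families.
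\end{abstract}

\tableofcontents

\section{Introduction}

Many problems with prescribed margins ask for the dimension of a weight space in an irreducible representation. For $\mathfrak{gl}_n$ these dimensions are the Kostka numbers, which include the number of contingency tables with given margins and of tournaments with given scores. The symplectic and orthogonal algebras supply the nonbipartite counterparts, such as multigraphs with given degrees. In each classical type the multiplicity counts interlacing integer arrays, called patterns, subject to linear constraints on their row sums.

Exact computation is possible in polynomial time when the rank is fixed \cite{Bar,CDW}. It is $\#$P-hard when the rank varies \cite{Nar06}, so one asks for a fully polynomial randomized approximation scheme (FPRAS). Patterns are lattice points of a polytope, but volume algorithms help only when that polytope is wide in every direction.

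Two lines of earlier work bear on the question. The first concerns margins. Fu, Qin and Wang \cite{FQW} proved the conjecture of Kannan, Tetali and Vempala \cite{KTV} for binary matrices. They used Caputo's method \cite{Cap} to reduce the gap of a two-row heat-bath chain to an inequality for three rows, and they named integer tables as the next target. Preprints of OpenAI \cite{OAI} have since announced rapid mixing of the switch chain on simple graphs, and polynomial-time sampling and approximate counting of integer tables. Chen and Liu \cite{CL} gave an FPRAS for common bases of two matroids.

The second line concerns multiplicities directly. Narayanan \cite{Nar13} approximated Littlewood--Richardson coefficients that lie deep inside their cone. Narayanan and Srivastava \cite{NS} studied volumes of Kostka polytopes. Leake and Zhang \cite{LZ} recently approximated all Kostka numbers deterministically, within a simply exponential factor. These results are for type A. We know of no earlier approximation scheme for general symplectic or orthogonal weight multiplicities, even with unary input.

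This paper gives an FPRAS in every type, with no condition on the weights. Our starting point is a restatement of the three-row inequality of \cite{FQW}: if the three rows are put in random order, the maximal correlation between the first and the last is at most $1/2$. This form makes sense for patterns, where only neighboring steps can be resampled together. The constant $1/2$ is the threshold for local-to-global arguments along a path, as in Kassabov \cite{Kas} and Leake, Lindberg and Oveis Gharan \cite{LLO}.

The proof in \cite{FQW} uses the symmetry between columns, which patterns do not have. We instead regard a function on patterns as an operator on the weight space, and replace conditional expectations by projections onto commutants of Casimir operators. The correlation bound then follows from the commutation relations alone. These are the relations of the Casimir connection \cite{MTL}. The inequality was suggested by the Hodge index theorem on Speyer's families of Schubert problems \cite{Spe} and by the parabolic Bogomolov--Gieseker inequality for line arrangements \cite{Pan}, but its proof is elementary.

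The price of passing to operators is an irreducibility hypothesis, which can fail \cite{MTL}. We remove it from the algorithm by raising the rank by one, at the cost of a factor $2n+1$ in dimension. We do not determine the gap when the hypothesis fails, and the method does not approximate general tensor product multiplicities.

\section{Main Result}

Let $V_\lambda$ be the irreducible module of highest weight $\lambda$, and let $m_\lambda(\mu)$ be the dimension of its $\mu$-weight space.

Until Section~\ref{sec:final}, $\g$ is $\mathfrak{gl}_n$, $\mathfrak{so}_{2n+1}$, $\mathfrak{sp}_{2n}$ or $\mathfrak{so}_{2n}$, of type A, B, C or D. We use the standard orthonormal coordinates $e_1,\dots,e_n$ on weights and write $|x|$ for the sum of the entries of $x$. In type A we shift so that $\lambda_n\ge0$. For $S\subseteq[n]$, let $\g_S$ be the subalgebra of the same type on the coordinates in $S$, with $\g_\varnothing=0$.

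Let $\nu$ and $\gamma$ be highest weights of ranks $i-1$ and $i$, with all entries congruent modulo $\Z$. We define \emph{links} from $\nu$ to $\gamma$. In type A there is one link, of weight $|\gamma|-|\nu|$, if $\gamma_1\ge\nu_1\ge\gamma_2\ge\dots\ge\gamma_i$, and none otherwise. In the other types, let a bar replace the last entry of a vector by its absolute value. Consider vectors $x$, with entries in the same class modulo $\Z$, such that
\[
\bar\gamma_1\ge x_1\ge\bar\gamma_2\ge\dots\ge\bar\gamma_i\ge x_i\ge0,
\qquad
x_1\ge\bar\nu_1\ge x_2\ge\dots\ge\bar\nu_{i-1}\ge x_i,
\]
and put $w=2|x|-|\bar\nu|-|\bar\gamma|$.
\begin{itemize}
\item In type C, each $x$ is a link of weight $w$.
\item In type B, each $x$ gives a link of weight $w$, and a second link of weight $w-1$ if $x_i>0$.
\item In type D, the entry $x_i$ is set to $0$, also in the half-integral case. The link has weight $-\sgn(\gamma_i)\sgn(\nu_{i-1})w$, where a zero or missing entry has sign $+1$.
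\end{itemize}
We use the classical branching rule in the following form; see \cite{Tsu,Mol}. If $|S|=i-1$ and $a\notin S$, then the number of links of weight $t$ is the dimension of the subspace of $\Hom_{\g_S}(V_\nu,V_\gamma)$ of weight $t$ in coordinate $a$. Here $V_\gamma$ is a $\g_{S\cup\{a\}}$-module.

An \emph{order} is a permutation $\sigma$ of $[n]$. Put $S_i=\{\sigma(1),\dots,\sigma(i)\}$. A \emph{pattern} for $(\lambda,\mu)$ in the order $\sigma$ consists of highest weights $\varnothing=\lambda^{(0)},\lambda^{(1)},\dots,\lambda^{(n)}=\lambda$, called its \emph{spine}, and for each $i$ a link of weight $\mu_{\sigma(i)}$ from $\lambda^{(i-1)}$ to $\lambda^{(i)}$. By the branching rule there are $m_\lambda(\mu)$ patterns in each order.

\begin{theorem}[Main theorem]\label{thm:main}
There is a randomized algorithm which, given the type of a complex semisimple Lie algebra, a dominant integral weight $\lambda$, a weight $\mu$, and $0<\varepsilon<1$, returns a number within a factor $1\pm\varepsilon$ of $m_\lambda(\mu)$ with probability at least $3/4$. Its running time is polynomial in the rank, the bit length of $(\lambda,\mu)$, and $1/\varepsilon$.

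In the classical types, if $m_\lambda(\mu)>0$, a pattern in any given order can be sampled within total variation distance $\varepsilon$ of uniform, in time polynomial in the rank, the bit length, and $\log(1/\varepsilon)$.
\end{theorem}

The \emph{pattern chain} $P$ runs on the pairs $(\sigma,T)$, where $T$ is a pattern in the order $\sigma$. It picks $i\in[n-1]$ uniformly and exchanges $\sigma(i)$ with $\sigma(i+1)$ with probability $1/2$. It then resamples $\lambda^{(i)}$ and the two adjacent links uniformly. The two orders allow the same number of choices, since both count one weight space of $\Hom_{\g_{S_{i-1}}}(V_{\lambda^{(i-1)}},V_{\lambda^{(i+1)}})$. Hence
\[
P=\frac1{n-1}\sum_{i=1}^{n-1}P_i,
\]
where each $P_i$ is a conditional expectation for the uniform measure.

Choose root vectors $E_\beta$ so that $E_\beta$ and $E_{-\beta}$ pair to $1$ under the trace form and are adjoint for an inner product on $V_\lambda$. Put
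\[
\kappa_\beta=E_\beta E_{-\beta}+E_{-\beta}E_\beta ,
\]
and $\kappa_\beta=0$ if $\beta$ is not a root. These self-adjoint operators preserve weight spaces. Call $(\lambda,\mu)$ \emph{irreducible} if the $\mu$-weight space is nonzero and only scalars commute with all the $\kappa_\beta$ on it.

\begin{theorem}[Spectral gap]\label{thm:gap}
If $n\ge2$ and $(\lambda,\mu)$ is irreducible, then
\[
\gap(P)=\frac{1-\cos(\pi/n)}{n-1}.
\]
\end{theorem}

\begin{remark}[Sharpness]\label{rem:sharp}
The position $\sigma^{-1}(1)$ performs a lazy walk on a path. So $\cos\bigl(\pi(\sigma^{-1}(1)-\frac12)/n\bigr)$ is an eigenfunction of $I-P$ with the eigenvalue above, and only the lower bound needs proof.
\end{remark}

\begin{corollary}\label{cor}
Each of the following has an FPRAS with binary input: Kostant's partition function of any finite root system; the number of multigraphs with given degrees, with or without loops; and the number of contingency tables with given margins.
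\end{corollary}

The last case was announced in \cite{OAI}.

\section{Comparison to an Operator-valued Chain}

\subsection{Casimir operators}

Let $\cH$ be the $\mu$-weight space of $V_\lambda$. For $S\subseteq[n]$, let $K_S$ be the sum of $\kappa_\beta$ over the positive roots supported in $S$. On $\cH$ it differs from the quadratic Casimir element of $\g_S$ by a scalar. We abbreviate $K_{S\cup\{a\}}$ to $K_{Sa}$, $\kappa_{e_a\pm e_b}$ to $\kappa_{a\pm b}$, and so on. The following relations hold on $\cH$.
\begin{enumerate}
\item[(C1)] $K_S$ commutes with $\kappa_\beta$ if $\beta$ is supported in $S$. In particular it commutes with $K_{S'}$ for $S'\subseteq S$.
\item[(C2)] $\kappa_{a\pm b}$ commutes with $\kappa_\beta$ if the support of $\beta$ avoids $a$ and $b$.
\item[(C3)] For any signs $\epsilon_a,\epsilon_b,\epsilon_c$, the sum of $\kappa_\beta$ over $\beta=\epsilon_ae_a-\epsilon_be_b$, $\epsilon_be_b-\epsilon_ce_c$, $\epsilon_ae_a-\epsilon_ce_c$ commutes with each of its terms.
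\end{enumerate}
Relation (C1) is the centrality of the Casimir element. In (C2) the root vectors themselves commute. In (C3) the sum is, up to an additive scalar, the Casimir element of a copy of $\mathfrak{sl}_3$, except in type A with mixed signs, where only one term is present.

Give $\End(\cH)$ the Hilbert--Schmidt inner product. If $A$ is self-adjoint on $\cH$, then $\ad A=[A,\cdot\,]$ is self-adjoint on $\End(\cH)$. Let $\cK$ be the space of functions $F$ from orders to $\End(\cH)$ such that $F(\sigma)$ commutes with $K_{S_1},\dots,K_{S_n}$. Its norm is given by $\norm F^2=\sum_\sigma\norm{F(\sigma)}^2$.

Let $\tau_i$ be the transposition of $i$ and $i+1$, and put
\[
U_i=\bigl\{F\in\cK:\ F(\sigma)=F(\sigma\tau_i)\text{ and }[\kappa_{\sigma(i)\pm\sigma(i+1)},F(\sigma)]=0\text{ for all }\sigma\bigr\}.
\]
Let $R_i$ be the orthogonal projection of $\cK$ onto $U_i^\perp$, and let $Q=\sum_iR_i$.

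\subsection{Spectral gap comparison}

\begin{lemma}[Comparison]\label{lem:compare}
If $(\lambda,\mu)$ is irreducible and every positive eigenvalue of $Q$ is at least $\delta$, then $\gap(P)\ge\delta/(n-1)$.
\end{lemma}

\begin{proof}
For all $S,a,\nu,\gamma$, fix an orthonormal basis of the weight-$\mu_a$ part of $\Hom_{\g_S}(V_\nu,V_\gamma)$, consisting of isometries and indexed by links. Composing along a pattern gives, for each order $\sigma$, an orthonormal basis of $\cH$ indexed by patterns. Its vectors are eigenvectors of every $K_{S_i}$. Let $\Pi_{\sigma,T}$ be the corresponding rank-one projections. Then
\[
f\longmapsto\widehat f,\qquad \widehat f(\sigma)=\sum_Tf(\sigma,T)\,\Pi_{\sigma,T},
\]
is an isometry from the functions on states, with counting measure, into $\cK$.

We claim that $\widehat{P_if}\in U_i$. Fix the data left unchanged by the $i$th update, and write $S=S_{i-1}$ and $\{a,b\}=\{\sigma(i),\sigma(i+1)\}$. These data determine a vector $v\in V_{\lambda^{(i-1)}}$ and a $\g_{S\cup\{a,b\}}$-embedding $\psi:V_{\lambda^{(i+1)}}\to V_\lambda$. For either order of $a$ and $b$, the basis vectors compatible with the data span
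\[
\bigl\{\psi\phi v:\ \phi\in\Hom_{\g_S}(V_{\lambda^{(i-1)}},V_{\lambda^{(i+1)}})\text{ of weight }(\mu_a,\mu_b)\bigr\}.
\]
The elements $\kappa_{a\pm b}$ lie in $U(\g_{S\cup\{a,b\}})$ and commute with $\g_S$. So they preserve this subspace and commute with the projection onto it. This proves the claim, and therefore $\norm{R_i\widehat f}\le\norm{f-P_if}$.

An element of $\ker Q=\bigcap_iU_i$ is a constant function whose value commutes with every $\kappa_{a\pm b}$ and every $K_{\{a\}}$, hence with every $\kappa_\beta$. By irreducibility this value is a scalar. If $f$ has mean zero, then $\sum_\sigma\operatorname{tr}\widehat f(\sigma)=0$, so $\widehat f\perp\ker Q$. Thus
\[
\sum_i\norm{f-P_if}^2\ge\ip{\widehat f}{Q\widehat f}\ge\delta\norm f^2. \qedhere
\]
\end{proof}

\section{Reduction to Three Coordinates}

The next lemma is the angle argument of \cite{FNW,Kas}, applied to the spaces $U_i$.

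\begin{lemma}[Three-coordinate reduction]\label{lem:reduce}
Suppose that for $1\le i\le n-2$,
\begin{equation}\label{eq:angle}
|\ip FG|\le\tfrac12\norm F\norm G
\end{equation}
for all $F\in U_{i+1}$ and $G\in U_i$ orthogonal to $U_i\cap U_{i+1}$. Then every positive eigenvalue of $Q$ is at least $1-\cos(\pi/n)$.
\end{lemma}

\begin{proof}
We first show that $R_i$ and $R_j$ commute when $j\ge i+2$. Restrict to one coset of $\langle\tau_i,\tau_j\rangle$. Let $a,b$ occupy positions $i,i+1$, let $c,d$ occupy positions $j,j+1$, and put $S=S_{i-1}$ and $S'=S_{j-1}$. By (C1) and (C2), each of $K_{Sa},K_{Sb},\kappa_{a\pm b}$ commutes with each of $K_{S'c},K_{S'd},\kappa_{c\pm d}$. All of them commute with $K_{S_l}$ for $l\ne i,j$.

Let $W$ be the commutant of these $K_{S_l}$, and view $W$-valued functions on the coset as $W\otimes\mathbb C^2\otimes\mathbb C^2$. Let $p_i$ project onto the functions for which $F(\sigma)$ commutes with $K_{S_i}$. Let $q_i\le p_i$ also impose the two conditions in the definition of $U_i$. Both projections belong to the algebra generated by $\ad K_{Sa}$, $\ad K_{Sb}$, $\ad\kappa_{a\pm b}$ and the operators on the first $\mathbb C^2$. They therefore commute with the analogous $p_j$ and $q_j$. The projections onto $\cK$, $U_i$ and $U_j$ are $p_ip_j$, $q_ip_j$ and $p_iq_j$. So $R_i$ and $R_j$ commute, and $\ip{R_iF}{R_jF}\ge0$.

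For adjacent indices, decompose $\cK$ orthogonally into irreducible invariant subspaces for $R_i$ and $R_{i+1}$. These have dimension one or two. A one-dimensional piece contributes nonnegatively to $\ip{R_iF}{R_{i+1}F}$. In a two-dimensional piece, the ranges of $R_i$ and $R_{i+1}$ are lines at the same angle as their kernels. Hence \eqref{eq:angle} and Cauchy--Schwarz give $\re\ip{R_iF}{R_{i+1}F}\ge-\frac12a_ia_{i+1}$, where $a_i=\norm{R_iF}$. It follows that
\[
\norm{QF}^2\ge\sum_{i=1}^{n-1}a_i^2-\sum_{i=1}^{n-2}a_ia_{i+1}
\ge\Bigl(1-\cos\frac\pi n\Bigr)\sum_ia_i^2
=\Bigl(1-\cos\frac\pi n\Bigr)\ip F{QF},
\]
because a path on $n-1$ vertices has largest eigenvalue $2\cos(\pi/n)$. Now take $F$ to be an eigenvector.
\end{proof}

\section{Analysis of the Three-coordinate Model}

\subsection{An operator Hodge index inequality}

\begin{lemma}\label{lem:hodge}
Let $d_1,\dots,d_s,\omega$ be vectors in a real space with a symmetric form of signature $(1,r)$. Assume that $d_i\cdot d_j\ge0$ for $i\ne j$, that $\omega\cdot d_i>0$ for all $i$, and that $\omega\cdot\omega>0$. Let $t_1,\dots,t_s$ be self-adjoint operators on a finite-dimensional Hilbert space $W$ such that
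\[
\sum_id_i\otimes t_i=0,\qquad \bigcap_i\ker t_i=0,\qquad [t_i,t_j]=0\ \text{ whenever }d_i\cdot d_j\ne0 .
\]
If $F_1,\dots,F_s\in W$ satisfy $t_jF_i=0$ whenever $d_i\cdot d_j\ne0$, then
\[
\sum_{i,j}(d_i\cdot d_j)\ip{F_i}{F_j}\le0 .
\]
\end{lemma}

\begin{proof}
Write $B(F,G)=\sum_{i,j}(d_i\cdot d_j)\ip{F_i}{G_j}$. The operator $h=\sum_i(\omega\cdot d_i)|t_i|$ is positive definite. Put
\[
v=h^{-1}\sum_i(\omega\cdot d_i)F_i,\qquad G_i=|t_i|v .
\]
The hypothesis on $F$ gives $B(F,G)=0$. Commuting self-adjoint operators satisfy $|t_i||t_j|\ge t_it_j$, with equality if $i=j$. Therefore
\[
B(G,G)\ge\sum_{i,j}(d_i\cdot d_j)\ip{t_iv}{t_jv}=0 .
\]
By the choice of $v$, the vector $\sum_id_i\otimes(F_i-G_i)$ lies in $\omega^\perp\otimes W$, and the form is negative definite on $\omega^\perp$. Hence $0\ge B(F-G,F-G)=B(F,F)+B(G,G)\ge B(F,F)$.
\end{proof}

\subsection{Proof of the three-coordinate inequality}

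\begin{proposition}\label{prop:angle}
Inequality \eqref{eq:angle} holds for every $(\lambda,\mu)$.
\end{proposition}

\begin{proof}
Both $U_i$ and $U_{i+1}$ split over the cosets of $\langle\tau_i,\tau_{i+1}\rangle$, so we work on one coset. Put $S=S_{i-1}$, and let $a,b,c$ denote the next three coordinates, in any arrangement. Let $W$ be the commutant of the $K_{S_l}$ with $l\ne i,i+1$. In particular $\ad K_S$ and $\ad K_{Sabc}$ vanish on $W$.

An element $F\in U_{i+1}$ depends only on which of the three coordinates comes first, and $G\in U_i$ only on which comes last. Their values $F_a,G_c\in W$ satisfy
\begin{equation}\label{eq:commute}
\begin{aligned}
&F_a\text{ commutes with }K_{Sa},\ K_{Sab},\ K_{Sac},\ \kappa_{b\pm c},\\
&G_c\text{ commutes with }K_{Sab},\ K_{Sa},\ K_{Sb},\ \kappa_{a\pm b}.
\end{aligned}
\end{equation}
We have $\norm F^2=2\sum_a\norm{F_a}^2$, likewise for $G$, and $\ip FG=\sum_{a\ne c}\ip{F_a}{G_c}$. Since $F$ and $G$ can be rescaled separately, it suffices to prove
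\begin{equation}\label{eq:hexagon}
2\re\sum_{a\ne c}\ip{F_a}{G_c}\le\sum_a\norm{F_a}^2+\sum_c\norm{G_c}^2 .
\end{equation}

In the projective plane with coordinates $z_a,z_b,z_c$, consider the nine lines of the forms $z_a=0$ and $z_a\pm z_b=0$. Attach to them the operators
\[
t(z_a=0)=\ad(K_{Sa}-K_S),\qquad t(z_a\pm z_b=0)=\ad\kappa_{a\pm b}.
\]
These preserve $W$, and their sum is $\ad(K_{Sabc}-K_S)$, which is zero there. Let $W_0$ be their common kernel in $W$, and let $W_1$ be its orthogonal complement. The components of $F_a$ and $G_c$ in $W_0$ and $W_1$ still satisfy \eqref{eq:commute}, so we treat the two spaces separately.

Constant functions with values in $W_0$ belong to $U_i\cap U_{i+1}$. Hence the $W_0$-components satisfy $\sum_aF_a=0$. The left side of \eqref{eq:hexagon} is then $-2\re\sum_a\ip{F_a}{G_a}$, and the inequality holds.

For $W_1$, mark seven points: the three points $p_c=\{z_a=z_b=0\}$ and the four points $(1:\pm1:\pm1)$. For a marked point $p$, let $t(p)$ be the sum of $t(L)$ over our lines $L$ through $p$. Thus $t(p_c)=\ad K_{Sab}$ on $W$. Take a real space with an orthogonal basis consisting of a vector $\ell$ of square $1$ and seven vectors $d(p)$ of square $-1$. Put
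\[
d(L)=\ell-\sum_{p\in L}d(p),\qquad \omega=5\ell-\sum_pd(p).
\]
We check the hypotheses of Lemma~\ref{lem:hodge} for the sixteen pairs $(d,t)$. We have $\sum d\otimes t=\ell\otimes\sum_Lt(L)=0$. Each line has at most three marked points, so $\omega$ has the required positivity. The product of two distinct vectors $d$ equals $1$ in the following cases, and $0$ otherwise:
\begin{itemize}
\item a line and a marked point on it;
\item a line $z_a=0$ and a line $z_b\pm z_c=0$.
\end{itemize}
The corresponding operators commute, by (C1) or (C3) in the first case and by (C2) in the second.

Place $F_a$ on the line $z_a=0$, place $G_c$ at $p_c$, and place $0$ elsewhere. Then \eqref{eq:commute} is exactly the remaining hypothesis of the lemma. The six vectors $d$ involved have square $-1$. The only nonzero products between two of them are $d(z_a=0)\cdot d(p_c)=1$ for $a\ne c$. So the conclusion of the lemma is \eqref{eq:hexagon}.
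\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Combine Proposition~\ref{prop:angle}, Lemmas~\ref{lem:reduce} and~\ref{lem:compare}, and Remark~\ref{rem:sharp}.
\end{proof}

\section{Irreducibility after Adding a Coordinate}

Let $\cV$ be the set of weights of the vector representation. It consists of the $e_a$ in type A, the $\pm e_a$ in types C and D, and the $\pm e_a$ together with $0$ in type B. We write $m$ for $m_\lambda$.

\begin{lemma}[Monotonicity]\label{lem:mono}
\begin{enumerate}
\item[(a)] If $\xi'-\xi$ is an integer multiple of a root and $\norm{\xi'}\ge\norm\xi$, then $m(\xi')\le m(\xi)$.
\item[(b)] Let $\cV'$ consist of the elements of $\cV$ supported in a given set of at least two coordinates. If $u\in\cV'$ minimizes $\norm{\eta-u}$, then $m(\eta-v)\le m(\eta-u)$ for all $v\in\cV'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because characters of $\mathfrak{sl}_2$ are symmetric and unimodal. In (b), $u-v$ is a multiple of a root unless the type is D and $v=-u$. In that case $v$ maximizes $\norm{\eta-v}$, and we apply (a) twice, through a third element of $\cV'$.
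\end{proof}

\begin{proposition}[Lifting]\label{prop:lift}
Let $n\ge3$. Let $\mu$ be dominant with $\mu_1<\lambda_1$, and suppose that $m(\mu+e_1-e_a)>0$ for every $a\in[n]$. Add a coordinate $0$ in front and put
\[
\lambda^+=(\lambda_1+1,\ \lambda),\qquad \mu^+=(\lambda_1,\ \mu+e_1).
\]
Then $(\lambda^+,\mu^+)$ is irreducible, and $m_{\lambda^+}(\mu^+)\le(2n+1)\,m(\mu)$.
\end{proposition}

\begin{proof}
Put $\eta=\mu+e_1$. The vectors of $V_{\lambda^+}$ with weight $\lambda_1+1$ in coordinate $0$ form a copy of the $\g$-module $V_\lambda$. For $v\in\cV$, let $L_v$ be its weight space of weight $\eta-v$. Let $\cH$ be the $\mu^+$-weight space, and let $\iota_v=E_{v-e_0}:L_v\to\cH$. The Poincar\'e--Birkhoff--Witt (PBW) theorem gives $\cH=\sum_v\iota_vL_v$. Lemma~\ref{lem:mono}(b) with $u=e_1$ gives $\dim L_v\le m(\mu)$, which proves the dimension bound. Each $\iota_v$ is injective, since the weight of $L_v$ pairs positively with the root $e_0-v$. In particular $\cH\neq0$.

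Let $X\in\End(\cH)$ commute with every $\kappa_\beta$. On $\cH$, the operator $\kappa_{e_0-v}$ equals $2\iota_v\iota_v^*$ plus a scalar. So $X$ preserves the image of $\iota_v$, and there is $X_v\in\End(L_v)$ with $X\iota_v=\iota_vX_v$ and $X_v\iota_v^*=\iota_v^*X$. Call a map $Y:L_v\to L_u$ \emph{compatible} if $X_uY=YX_v$. If $v-u$ is a root, then $\iota_u^*\iota_v=[E_{e_0-u},E_{v-e_0}]$ on $L_v$, and this is a nonzero multiple of $E_{v-u}$. Hence $E_{v-u}:L_v\to L_u$ is compatible.

A \emph{walk} is a sequence $v_0,\dots,v_r$ in $\cV$ whose steps $\beta_j=v_{j-1}-v_j$ are roots. Its operator $E_{\beta_r}\cdots E_{\beta_1}:L_{v_0}\to L_{v_r}$ is compatible. We need two facts about walks.

First, every multiset of roots with sum $v-u$ contains the steps of a walk from $v$ to $u$. Indeed, suppose we have reached $c\ne u$, so that the unused roots sum to $c-u$. If $c\ne0$, one of them has $\ip\beta c>0$. If $c=0$, the type is B and by parity one of them is short. In both cases $c-\beta\in\cV$, and we continue.

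Second, a nonempty multiset of roots with sum zero contains the steps of a nonempty closed walk based at some $e_a$. To see this, start with a root whose $a$th coordinate is positive and apply the first fact.

We now prove, by induction on $d$, that every element of $U(\g)$ of degree at most $d$ and weight $v-u$ is compatible as a map $L_v\to L_u$. Cartan elements act on weight spaces by scalars, and reordering a monomial changes it by terms of lower degree. So it suffices to treat each product of $d$ root vectors in one order of our choice.

If $u\ne v$, order the product as a nonempty walk followed by a shorter product of weight zero. It is compatible by induction. If $u=v$, split off a closed walk. Induction applies again, unless the whole product is the operator $Y$ of a closed walk based at some $e_a$.

In this last case put $D_w=[X_w,Y]\in\End(L_w)$ for each $w\in\cV$. Then $D_{e_a}=0$. For a single step $E:L_w\to L_{w'}$, the commutator $[Y,E]$ has degree at most $d$ and nonzero weight, so we have just shown that it is compatible. This says that $D_{w'}E=ED_w$. Hence every walk from $w$ to $e_a$ kills the image of $D_w$. By the first fact and induction on degree, every element of $U(\g)$ of weight $w-e_a$ is a sum of products in which such a walk acts first. So the submodule of $V_\lambda$ generated by the image of $D_w$ has no component in $L_{e_a}$. Since $L_{e_a}\ne0$ and $V_\lambda$ is irreducible, $D_w=0$. This completes the induction.

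By Burnside's theorem, $U(\g)$ maps onto $\End(V_\lambda)$. Thus every linear map $L_v\to L_u$ is compatible. The $X_v$ are therefore one common scalar, and so is $X$.
\end{proof}

The next lemma shows when the proposition applies. Let $\alpha_j$ be the simple roots.

\begin{lemma}\label{lem:cases}
Let $n\ge3$, let $\mu$ be dominant with $\mu_n\ge0$, and suppose that $\lambda-\mu=\sum_js_j\alpha_j$ with integers $s_j\ge1$. Then either the hypotheses of Proposition~\ref{prop:lift} hold, or the type is B, $\lambda_n=\mu_n=0$ and $|\lambda|=|\mu|+1$.
\end{lemma}

\begin{proof}
We have $\lambda_1-\mu_1=s_1>0$. The weights of $V_\lambda$ are the points congruent to $\lambda$ modulo the root lattice that lie in the convex hull of its Weyl orbit. If $\mu+e_1-e_a$ is not a weight, there are thus a fundamental coweight $\varpi_j$ and a Weyl conjugate $h$ of it with
\[
h_1-h_a>\ip\lambda{\varpi_j}-\ip\mu h=s_j+\ip\mu{\varpi_j-h}.
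\]
The right side is an integer and is at least $s_j\ge1$. The left side is at most $2$. So $h_1=1$, $h_a=-1$, $s_j=1$ and $\ip\mu h=\ip\mu{\varpi_j}$.

This excludes type A and the coweights with entries $\pm\frac12$. Hence $\varpi_j=e_1+\dots+e_j$ with $j\ge2$. Since $\ip\mu h\le\mu_1+\dots+\mu_{j-1}$, we get $\mu_j=0$. Then $1=s_j=s_{j-1}+\lambda_j$ forces $\lambda_j=0$. So $\lambda$ and $\mu$ vanish from coordinate $j$ on, and $|\lambda|-|\mu|=1$. In types C and D this difference is even.
\end{proof}

\section{Implementing a Heat-bath Step}

We use Barvinok's theorem \cite{Bar} that the lattice points of a rational polytope of bounded dimension can be counted in polynomial time. By bisection they can also be sampled. In particular, multiplicities in rank at most two can be computed exactly. The rounding below follows Dyer \cite{Dye}.

\begin{lemma}[Two-step sampling]\label{lem:step}
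Given $\lambda^{(i-1)}$, $\lambda^{(i+1)}$ and two link weights, a uniform choice of $\lambda^{(i)}$ and the two links, if one exists, can be generated by rejection sampling. Each trial takes polynomial time and succeeds with inverse polynomial probability. The same holds for a single link.
\end{lemma}

\begin{proof}
We treat two steps; one step is the same with fewer rows. Constants in this proof are absolute.

\emph{Step 1: level sets.}
Split into cases according to which links are second links in type B, and according to the sign of the last entry of $\lambda^{(i)}$ in type D. Omit the entries set to zero in type D, and subtract $\frac12$ from half-integral entries.

In each case the unknowns form at most three interlacing rows between two given rows. We obtain the set $\cX$ of order-preserving maps from a poset of size $O(n)$ to $\{0,\dots,H\}$ that take prescribed values on some marked elements. Here $H$ is the largest prescribed value, and a lower bound of $1$ on a last entry is imposed by an extra marked element. We must sample from
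\[
\cX_0=\{x\in\cX:\varphi(x)=\xi\},
\]
where $\xi\in\Z^2$ and the two coordinates of $\varphi$ are integer combinations of row sums with bounded coefficients.

Identify subsets of the poset with their indicator functions. Each $x\in\cX$ is the sum of its nested level sets $\{x\ge h\}$, $1\le h\le H$. Group the levels into $J=O(n)$ blocks according to which marked elements have value at least $h$. Let $G_j$ be the length of block $j$, and let $\cF_j$ be the family of upper sets containing exactly those marked elements. Discard the case if some $\cF_j$ is empty. Any sum using $G_j$ members of $\cF_j$ for each $j$ belongs to $\cX$, whether or not the members are nested.

An upper set meets adjacent rows in initial segments whose lengths differ by at most one. So $|\cF_j|$ is bounded, and so is $\varphi(F'-F)$ for $F,F'\in\cF_j$. Call such a difference $F'-F$ a \emph{move}, and let $R=\sum_j|\cF_j|^2$. A \emph{frame} is a set of at most two moves with linearly independent images under $\varphi$. Let $N=O(n^2)$ be the number of frames. Fix a constant $D$ so that every vector of $D\Z^2$ in the span of the images of a frame is an integer combination of them. Put
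\[
\Delta=\sum_jG_j\conv\varphi(\cF_j).
\]

\emph{Step 2: changing $\varphi$.}
We claim that if $x\in\cX$, $y\in D\Z^2$ and $\varphi(x)+Ry\in\Delta$, then adding an integer combination of some frame to $x$ gives $x'\in\cX$ with $\varphi(x')=\varphi(x)+y$.

Let $n_F$ be the number of level sets of $x$ equal to $F$. There are numbers $p_{F'}$, forming a probability vector on each $\cF_j$, with
\[
Ry=\sum_j\sum_{F,F'\in\cF_j}n_F\,p_{F'}\,\varphi(F'-F).
\]
So $y$ lies in the convex hull of $0$ and the vectors $n_F\varphi(F'-F)$. As we are in the plane, it lies in the convex hull of $0$ and at most two independent such vectors. The resulting coefficients of the moves are nonnegative integers, and together they remove at most $n_F$ copies of any $F$. This proves the claim.

\emph{Step 3: a window around $\xi$.}
There is a fixed finite set $\mathcal U$ of nonzero integer vectors such that $\Delta$ is cut out by inequalities with normals in $\mathcal U$. Discard the case if $\xi\notin\Delta$. Otherwise put $s(u)=\max_{z\in\Delta}u\cdot z-u\cdot\xi\ge0$. Let $u_1$ minimize $s$ on $\mathcal U$, and let $u_2$ minimize it among the vectors not parallel to $u_1$. Write $s_k=s(u_k)$.

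Expanding each $u\in\mathcal U$ in $u_1,u_2$ shows that, for a constant $C\ge1$, the bounds $|u_k\cdot y|\le s_k/C$ for $k=1,2$ imply $\xi+y\in\Delta$. Put $r_k=s_k/(2CR)$ and
\[
Y_q=\{y\in D\Z^2:\ |u_k\cdot y|\le qr_k\text{ for }k=1,2\},\qquad q=1,2.
\]
Cutting the parallelogram into $16$ cells and taking differences within each gives $|Y_2|\le16|Y_1|$. For $y\in Y_2$ we have $\xi\pm Ry\in\Delta$. So Step 2 applies in both directions between $\cX_0$ and the fiber over $\xi+y$. In particular that fiber has at most $N|\cX_0|$ elements.

\emph{Step 4: sampling from the window.}
Let $d_{kj}(x)\ge0$ be the sum, over the level sets $F$ of $x$ in block $j$, of $\max_{F'\in\cF_j}u_k\cdot\varphi(F'-F)$. If $\varphi(x)=\xi+y$, then $\sum_jd_{kj}(x)=s_k-u_k\cdot y$. Put $b_k=\max(1,\lfloor r_k/J\rfloor)$. Let $\cS$ be the set of $x\in\cX$ with $\varphi(x)\equiv\xi\pmod D$ and
\[
s_k-2r_k\le b_k\sum_j\lfloor d_{kj}(x)/b_k\rfloor\le s_k+r_k,\qquad k=1,2.
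\]
Rounding loses at most $r_k$. Hence $\cS$ contains all fibers over $\xi+Y_1$ and lies in the union of the fibers over $\xi+Y_2$. Thus $|\cS|\le16N|Y_1||\cX_0|$.

We count and sample $\cS$ by dynamic programming over the blocks. The state records the last level set, the partial sum of $\varphi$ modulo $D$, and the two partial sums of floors, which are $O(RJ)$. Within one block, fix the chain of distinct sets that occur. Their multiplicities, subject to given floors and residues, are the lattice points of a polytope of bounded dimension.

\emph{Step 5: rejection.}
Discard the case if $\cS$ is empty. Otherwise choose $x'\in\cS$ and a frame uniformly. Reject unless $\varphi(x')\in\xi+Y_1$ and an integer combination of the frame takes $x'$ to some $x\in\cX_0$. Let $c(x)$ be the number of choices that lead to $x$. It is computed by counting lattice points in the plane, and $c(x)\ge|Y_1|$ by Step 3. Accept with probability $|Y_1|/c(x)$.

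Each $x\in\cX_0$ is now returned with the same known probability $p=|Y_1|/(N|\cS|)$, and $p|\cX_0|\ge1/(16N^2)$. Finally, choose among the boundedly many cases with probabilities proportional to their values of $1/p$. The output is uniform, and the bound on the success probability is preserved.
\end{proof}

\section{Proofs of the Main Theorem and Corollary~\ref{cor}}\label{sec:final}

\subsection{Operations on patterns}

We use three operations. All rejection loops are truncated and all probabilities are rounded, with exponentially small error.

\emph{Changing coordinates.}
Exchanging two adjacent coordinates and resampling their two steps takes a uniform pattern in one order to a uniform pattern in the other. So we can pass between any two orders. Changing the sign of $\mu_a$ does not affect the law of the spine in types B and C. In type D it negates the last entry of $\lambda^{(i)}$ whenever $a\in S_i$. Given the spine, the links can be sampled by Lemma~\ref{lem:step}. We may therefore assume that $\mu$ is dominant and $\mu_n\ge0$.

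\emph{Outward moves.}
An \emph{outward move} replaces $\xi$ by $\xi'=\xi+d\beta$, where $d\ge0$ is an integer and $\beta$ is a root with $\ip\xi\beta\ge0$. Take an order that begins with two coordinates $a,b$ supporting $\beta$. For a pattern $T$ of weight $\xi$, put
\[
\rho(T)=\frac{m_{\lambda^{(2)}}(\xi'_a,\xi'_b)}{m_{\lambda^{(2)}}(\xi_a,\xi_b)}.
\]
This is computable, and lies in $[0,1]$ by Lemma~\ref{lem:mono}(a) in rank two. Summing over the part of the pattern from $\lambda^{(2)}$ upward gives, for uniform $T$,
\begin{equation}\label{eq:ratio}
\mathbb E\,\rho(T)=m(\xi')/m(\xi).
\end{equation}
If we accept $T$ with probability $\rho(T)$ and resample its first two steps with the new weights, we get a uniform pattern of weight $\xi'$. Conversely, any pattern of weight $\xi'$ can be turned into one of weight $\xi$ by replacing its first two steps.

\emph{Factoring.}
Suppose that $\mu$ is dominant, $\lambda-\mu=\sum s_j\alpha_j$, and some $s_j=0$. Let $\mathfrak l$ be the Levi subalgebra omitting $\alpha_j$. It is the product of $\mathfrak{gl}_j$ and $\g_{\{j+1,\dots,n\}}$; in type D, if $j=n-1$, we first change the sign of the last coordinate to make $j=n$. The $\mu$-weight space lies in the irreducible $\mathfrak l$-module of highest weight $\lambda$, which is killed by all positive root vectors outside $\mathfrak l$. So in this module a highest weight vector for $\mathfrak l\cap\g_S$ is one for $\g_S$, with the same weight. The spine of a uniform pattern is therefore obtained by concatenating, entry by entry, independent spines for the two factors.

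\begin{lemma}[A path to the boundary]\label{lem:path}
Let $n\ge3$, let $\mu$ be a dominant weight of $V_\lambda$, and put $L=\lambda_1-\mu_1$. There are weights $\xi(0)=\mu,\dots,\xi(L)$ with $\xi(t)_1=\mu_1+t$ and
\[
m(\xi(t+1))\ge m(\xi(t))/(2n).
\]
Given $t<t'$ in binary, one can compute in polynomial time $\xi(t)$ and at most $2n$ outward moves that take it to $\xi(t')$.
\end{lemma}

\begin{proof}
Put $\xi(t+1)=\xi(t)+e_1-v$, where $v\in\cV\setminus\{\pm e_1\}$ makes the norm smallest. Break ties by the smallest coordinate index, with $v=0$ last. Since $\xi(t)_1<\lambda_1$, the PBW theorem gives
\[
m(\xi(t))\le\sum_\beta m(\xi(t)+\beta),
\]
where $\beta$ ranges over the fewer than $2n$ roots with positive first coordinate. Each term is at most $m(\xi(t+1))$. This follows from Lemma~\ref{lem:mono}(b), and for $\beta=2e_1$ from part (a).

A step lowers the largest of the coordinates $2,\dots,n$ by one in absolute value, as long as that value is at least one. After that the steps repeat with period at most two. So we can compute how often each root $e_1-v$ is used before a given time. Group the steps between $t$ and $t'$ by root. Adding these roots in any order keeps the first coordinate largest in absolute value, so each group is an outward move.
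\end{proof}

\subsection{Sampling and counting}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Multiplicities are products over the simple factors of the algebra. For a factor of bounded rank, and so for each exceptional factor, they can be computed exactly from Kostant's multiplicity formula and Barvinok's theorem. Type A multiplicities are those of $\mathfrak{gl}_n$. We may thus assume that $\g$ is classical, $n\ge3$, $\mu$ is dominant and $\mu_n\ge0$. Then $m(\mu)>0$ exactly when $\lambda-\mu=\sum s_j\alpha_j$ with nonnegative integers $s_j$. We test this and assume that it holds.

\emph{Finding a pattern.}
The weight $\xi(L)$ of Lemma~\ref{lem:path} has first coordinate $\lambda_1$. With coordinate $1$ placed last, its patterns are the patterns of rank $n-1$ with highest weight $(\lambda_2,\dots,\lambda_n)$, followed by a unique link. Find one recursively, and reverse the outward moves to obtain a pattern of weight $\mu$.

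\emph{Sampling.}
Rank at most two is covered by Lemma~\ref{lem:step}. If some $s_j=0$, we factor and recurse. In the exceptional case of Lemma~\ref{lem:cases}, place coordinate $n$ last. The last link has $x_n=0$ and weight $0$, so $|\lambda|-|\lambda^{(n-1)}|$ is even. Also $\lambda^{(n-1)}_j\le\lambda_j$ for each $j$, and $|\lambda^{(n-1)}|\ge|\mu|=|\lambda|-1$. Hence $\lambda^{(n-1)}=(\lambda_1,\dots,\lambda_{n-1})$, and we recurse in rank $n-1$. There are $O(n)$ reductions in all.

In the remaining case Proposition~\ref{prop:lift} applies. Find a pattern for $(\lambda^+,\mu^+)$ and run the pattern chain from it, using Lemma~\ref{lem:step}. The chain is positive semidefinite, and its gap has order $n^{-3}$ by Theorem~\ref{thm:gap}. The logarithm of the number of states is $O(n^2\log(n+\lambda_1))$. By \cite[Theorem~12.4]{LP}, it is within $\varepsilon'$ of uniform after
\[
O\bigl(n^5\log(n+\lambda_1)+n^3\log(1/\varepsilon')\bigr)
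\]
steps. Now make the outward move from $\mu^+$ to $\mu^++e_0-e_1=(\lambda_1+1,\mu)$. By \eqref{eq:ratio} and Proposition~\ref{prop:lift}, a uniform pattern is accepted with probability at least $1/(2n+1)$. We repeat until acceptance. Moving coordinate $0$ to the end and deleting the last step leaves a pattern for $(\lambda,\mu)$. For $\varepsilon'$ polynomially small in $\varepsilon$ and $1/n$, its law is within $\varepsilon$ of uniform.

\emph{Counting.}
Put $r(t,t')=m(\xi(t'))/m(\xi(t))$ for $t\le t'$. This is a product of at most $2n$ expectations \eqref{eq:ratio} of variables in $[0,1]$. The sampler therefore estimates it to any inverse polynomial additive error, with exponentially small failure probability.

We first choose a schedule, using estimates $\widehat r$ with error at most $1/10$. Start at $t=0$. If $\widehat r(t,L)\ge1/2$, go to $L$. Otherwise binary search finds $t'>t$ with $\widehat r(t,t'-1)\ge1/2>\widehat r(t,t')$. Lemma~\ref{lem:path} then gives
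\[
\frac1{5n}\le r(t,t')\le\frac35,
\]
and we go to $t'$. The schedule has length $O(1+\log m(\mu))$, which is polynomial, and each of its ratios is at least $1/(5n)$.

We can thus estimate each ratio accurately enough to obtain $m(\xi(L))/m(\mu)$ within a factor $1\pm\varepsilon/(4n)$. The number $m(\xi(L))$ is a multiplicity in rank $n-1$, so we recurse, and in rank two we compute exactly. A union bound over the polynomially many estimates completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The module $V_\lambda$ is the quotient of the Verma module by the submodule generated by the vectors $E_{-\alpha_j}^{k_j+1}v_\lambda$, where $k_j=\ip\lambda{\alpha_j^\vee}$. Let $\xi=\sum s_j\alpha_j$. If $k_j\ge s_j$ for all $j$, then $m_\lambda(\lambda-\xi)$ is the number of multisets of positive roots with sum $\xi$. This is Kostant's partition function.

Next fix $j$, and take $k_j\ge s_j$ and $k_i=0$ for $i\ne j$. The relations with $i\ne j$ give a parabolic Verma module induced from a character, and the remaining relation does not affect the weight $\lambda-\xi$. So $m_\lambda(\lambda-\xi)$ counts the multisets of positive roots involving $\alpha_j$ that have sum $\xi$.

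In type D with $j=n$, these roots are the $e_a+e_b$ with $a<b$, and we count loopless multigraphs with degrees $\xi$. In type C the roots $2e_a$ are added and give loops. In type A the roots are the $e_a-e_b$ with $a\le j<b$, and we count contingency tables. In each case $\lambda$ can be chosen with polynomial bit length, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
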